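\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\def\Pic{\operatorname{Pic}}
\def\Nef{\operatorname{Nef}}
\def\Res{\operatorname{Res}}
\def\PGL{\operatorname{PGL}}
\def\vol{\operatorname{vol}}
\def\bA{\mathbb A}
\def\bG{\mathbb G}
\def\bP{\mathbb P}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\cO{\mathcal O}
\def\bh{\mathbf h}
\def\bt{\mathbf t}

\title[Manin's conjecture for rational quartic del Pezzo surfaces]{On Manin's conjecture for rational\\ quartic del Pezzo surfaces over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
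We prove Manin's conjecture, with Peyre's constant, for every non-minimal quartic del Pezzo surface with a rational point over an arbitrary global field. For the quartic del Pezzo fibrations recently studied by Tanimoto, this removes the truncation of the nef cone and all hypotheses on the size of the constant field, the characteristic, and the integral model. We cut the nef cone into chambers, and in each chamber a torsor turns the problem into a count of primitive vectors in lattices of rank two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT,BM,Pey95} describes the number of rational points of bounded anticanonical height on a Fano variety over a global field. For del Pezzo surfaces it becomes harder as the degree falls, and degree $4$ is the first in which the surfaces have moduli.

Over the function field of a curve over $\mathbb F_q$, rational points are sections of a fibration. Tanimoto \cite{Tan26a} recently counted these sections when the generic fiber is a non-split quadric blown up at a point of degree $4$. His main theorem requires characteristic $>5$ and a smooth wonderful model, that is, a smooth model with relatively big and nef anticanonical class whose geometric fibers are integral with canonical singularities. It counts the classes in a shrunken nef cone depending on a parameter $\epsilon$, and $q^\epsilon$ must exceed a constant depending on the fibration. Over a fixed field it therefore accounts for only part of the expected main term.

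Here we prove the full conjecture for these surfaces, without any of these hypotheses. The argument applies to all non-minimal quartic del Pezzo surfaces, and also to number fields.

\subsection{The main results}

Let $K$ be a global field and $X$ a smooth quartic del Pezzo surface over $K$ with $X(K)\neq\emptyset$. We assume that $X$ is \emph{non-minimal}: some non-empty set of pairwise disjoint lines is Galois stable. Then $X$ is $K$-rational. Conversely, over a perfect field every rational quartic del Pezzo surface is non-minimal \cite{Isk}.

Let $r$ be the Picard rank of $X$ and $U$ the complement of the sixteen lines. Let $H$ be the height attached to any adelic metric on $-K_X$. If $K$ is a function field with constant field $\mathbb F_q$, we require the non-zero values of all metrics to lie in $q^{\bZ}$, as they do for metrics given by a model. Since $X$ is rational, Peyre's constant is $\alpha(X)\tau(X)$; see Section~\ref{subsec:heights}. For function fields we put $\tau_q(X)=(\log q)^r\tau(X)$.

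\begin{theo}\label{theo:main}
Let $X$ be a non-minimal quartic del Pezzo surface with a rational point over a global field $K$.
\begin{enumerate}
\item If $K$ is a function field, there is a periodic function $c:\bZ\to\bR_{\geq0}$ of mean value $1$ such that, as $d\to\infty$,
\[
\#\{x\in U(K)\mid H(x)=q^d\}=(c(d)+o(1))\,\alpha(X)\tau_q(X)\,d^{r-1}q^d.
\]
If the Picard rank of $X$ is unchanged by constant field extension, then $c=1$.
\item If $K$ is a number field, then, as $B\to\infty$,
\[
\#\{x\in U(K)\mid H(x)\leq B\}\sim\alpha(X)\tau(X)\,B(\log B)^{r-1}.
\]
\end{enumerate}
\end{theo}

The setting of \cite{Tan26a} is the following special case.

\begin{coro}\label{coro:fibration}
Let $K$ be a global function field with constant field $\mathbb F_q$, where $q$ is any prime power. Let $X$ be a smooth quartic del Pezzo surface with a rational point, obtained by blowing up a smooth quadric at a closed point of degree $4$. Assume that $X$ has Picard rank $2$ over $K\overline{\mathbb F}_q$. Then
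\[
\#\{x\in X(K)\mid H(x)\leq q^d\}\sim(1-q^{-1})^{-1}\tau_q(X)\,d\,q^d.
\]
\end{coro}

Theorem~\ref{theo:main} is deduced from a count with respect to all heights at once, in the sense of \cite{Pey21}. Let $\bh:X(K)\to N_1(X)$ be the vector of logarithmic heights. Over function fields this count reads as follows.

\begin{theo}\label{theo:allheights}
In Theorem~\ref{theo:main}(1), assume that the Picard rank is unchanged by constant field extension. For $\beta\in N_1(X)_{\bZ}$ let $\mathsf N(\beta)$ be the number of $x\in U(K)$ with $\bh(x)=(\log q)\beta$. Then $\mathsf N(\beta)\ll q^{-K_X.\beta}$ for all $\beta$. Moreover, there are $r-1$ hyperplanes such that
\[
\mathsf N(\beta)\sim\tau_q(X)\,q^{-K_X.\beta}
\]
as $\beta\to\infty$ in any closed subcone of $\Nef_1(X)$ which meets these hyperplanes and the boundary of $\Nef_1(X)$ only at $0$.
\end{theo}

The general statements are Proposition~\ref{prop:upper} and Theorem~\ref{theo:sieve}.

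\begin{rema}
We do not treat minimal surfaces, that is, surfaces of Picard rank $1$ and minimal conic bundles. On the $r-1$ hyperplanes we prove only the upper bound, and we do not obtain a power saving in Theorem~\ref{theo:main}.
\end{rema}

\subsection{The method of proof}

The proof has three parts.

\subsubsection*{Chambers and quotient models}
The ten conic classes form five complementary pairs. Choosing from each pair the class of smaller height, whenever the Galois action allows a choice, cuts the nef cone into $2^{r-1}$ chambers. To each chamber we attach an \'etale algebra $F$ and a presentation of $U$ as a quotient of an open subset of $\Res_{F/K}\bP^1$. The group is trivial, a torus of rank one, $\PGL_2$, or $\bG_m\ltimes\bG_a^2$.

\subsubsection*{Lattices of rank two}
Unfolding the quotient identifies rational points with primitive vectors in a family of lattices of rank two over $F$. The inequalities defining the chamber say exactly that the expected number of vectors in each lattice is $\gg1$. The number of primitive vectors is always $O(1+\text{expected number})$, so we get an upper bound of the correct order on the whole nef cone.

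\subsubsection*{The sieve}
For an asymptotic formula we need most lattices to have no very short vector. In the main case such a vector gives a rational point of smaller height, and the upper bound shows that there are too few of those. The upper bound also controls the large primes in the sieve. No bounds on Betti numbers are used, which is why $q$ is unrestricted.

\subsection{Related work}

\subsubsection*{Number fields}
Split quintic del Pezzo surfaces are treated in \cite{dlB,BDW}. In degree $4$, de la Bret\`eche and Browning \cite{BB} proved the conjecture for one surface over $\mathbb Q$, and Browning and Sofos \cite{BS} found the order of magnitude for surfaces over $\mathbb Q$ with a conic bundle. Working with the smaller of two complementary conic heights is an idea of Salberger; see \cite{BSJ}. The bound for primitive vectors is familiar from work of Heath-Brown \cite{HB}.

\subsubsection*{Function fields}
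The method of \cite{Tan26a} is the homological sieve of Das, Lehmann, Tanimoto, and Tosteson \cite{DLTT}, who proved a truncated asymptotic for constant split quartic del Pezzo surfaces and large $q$. From \cite{Tan26a} we take the use of both contractions to a quadric, and our lattices of type I are the rank two bundles appearing there. Upper bounds for general quartic and cubic fibrations, for large $q$ and large characteristic, are in \cite{Tan26b}. Bernert, Faisant, and Glas \cite{BFG} count curves on split quintic del Pezzo surfaces for every $q$, by showing that certain vector bundles are balanced on average.

\subsubsection*{Quotients}
The presentation of a quintic del Pezzo surface by five points on a line is due to Skorobogatov \cite{Sko}. Our quotient by $\bG_m\ltimes\bG_a^2$ is a form of the Nagata action studied by Mukai \cite{Muk}. The unfolding follows Weil \cite{Weil}, and at one point we use the non-divergence argument of Margulis and Dani, in the form given in \cite{KM}.

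\section{Preliminaries}

\noindent{\bf Notation:}
We write $\bA$ for the adeles of $K$ and $\overline V$ for the base change of a variety $V$ to a separable closure. The absolute value $|\cdot|_v$ is the module of $K_v$, extended to $\overline K_v$, and $\|\cdot\|_v$ is the maximum norm. For finite $v$, the ring $\cO_v$ has residue field $k_v$ of order $q_v$. For infinite $v$ we set $q_v=2$. Implied constants may depend on $X$, on all fixed choices, and on an arbitrary $\epsilon>0$ where it appears. We often use the divisor bound
\[
\prod_{e_v>0}Ce_v\ll\Big(\prod_v q_v^{e_v}\Big)^\epsilon .
\]

\subsection{Heights and Peyre's constant}\label{subsec:heights}

Put $N_1(X)_{\bZ}=\operatorname{Hom}(\Pic X,\bZ)$ and $N_1(X)=N_1(X)_{\bZ}\otimes\bR$. Normalize Lebesgue measure so that this lattice has covolume $1$. Then
\[
\alpha(X)=r\vol\{\beta\in\Nef_1(X)\mid -K_X.\beta\leq1\}.
\]
The class $-K_X$ is primitive. Extend it to a basis of $\Pic X$ and choose adelic metrics on the other members. This defines $\bh:X(K)\to N_1(X)$ with $-K_X.\bh=\log H$.

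Let $V$ be a smooth projective rational variety of Picard rank $r_V$. An adelic metric on its canonical bundle gives measures $\omega_{V,v}$ on $V(K_v)$ and the Tamagawa measure \cite{Pey95,Pey12}
\[
\tau_V=\vol(\bA/K)^{-\dim V}\lim_{s\to1}(s-1)^{r_V}L(s,\Pic\overline V)\prod_vL_v(1,\Pic\overline V)^{-1}\omega_{V,v},
\]
where $L_v=1$ at infinite places. We put $\tau(X)=\tau_X(X(\bA))$.

\subsection{Points on the projective line}

For $y,y'\in\bP^1(\overline K_v)$ and $g\in\PGL_2(\overline K_v)$ put
\[
d_v(y,y')=\frac{|y\wedge y'|_v}{\|y\|_v\|y'\|_v},\qquad
j_v(g,y)=\frac{|\det g|_v\|y\|_v^2}{\|gy\|_v^2}.
\]
Let $k$ be a norm-preserving matrix sending a point $\zeta$ to $(0:1)$, and let $b=\operatorname{diag}(1,\lambda)k$ with $|\lambda|_v=\rho\leq1$. We say that $b$ \emph{expands} the ball with center $\zeta$ and radius $\rho$. We have
\begin{equation}\label{eq:expand}
j_v(b,y)=\frac{\rho}{\max(\rho,d_v(y,\zeta))^2}.
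\end{equation}
At infinite places we take $k$ unitary, and \eqref{eq:expand} holds up to bounded factors.

Now let $F$ be a global field. For $g\in\PGL_2(\bA_F)$ and $y\in\bP^1(F)$ put
\[
H(g,y)=\prod_u\frac{\|g_uy\|_u^2}{|\det g_u|_u},\qquad m(g)=\min_yH(g,y).
\]
We think of $g$ as a lattice of rank two. By Minkowski's theorem, $m(g)\ll1$.

\begin{lemm}\label{lemm:packing}
Uniformly in $g$, we have $H(g,y)H(g,y')\gg1$ for $y\neq y'$, and
\[
\#\{y\in\bP^1(F)\mid H(g,y)\leq B\}\ll1+B.
\]
\end{lemm}

\begin{proof}
The product formula gives $\prod_ud_u(gy,gy')=(H(g,y)H(g,y'))^{-1/2}$. Each factor is bounded, and is at most $1$ for finite $u$. This proves the first claim. It also shows that, at one fixed place, the points $gy$ with $H(g,y)\leq B$ are $\gg1/B$ apart. This proves the second.
\end{proof}

If $F$ is a number field, let $\mu_g$ be Lebesgue measure on $\bR$. If $F$ has constant field of order $q_F$, let $\mu_g$ be $2\log q_F$ times the counting measure on $\log|\det g|+(2\log q_F)\bZ$.

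\begin{lemm}\label{lemm:schanuel}
Fix $c\geq1$. Let $\varphi:\bR\times\bP^1(\bA_F)\to[-1,1]$ be supported on $|t-T|\leq c$. Assume that it depends on the finite components only through their reduction modulo an ideal, or effective divisor, $\mathfrak n$. For number fields assume also that it is $c$-Lipschitz in $t$ and in the infinite components. If $Q=m(g)e^T\geq1$, then
\[
\sum_{y\in\bP^1(F)}\frac{\varphi(\log H(g,y),gy)}{H(g,y)}
=\frac12\int\varphi\,d\mu_g\,d\tau_{\bP^1}+O\big((N\mathfrak n)^AQ^{-\eta}\big),
\]
where $A,\eta>0$ depend only on $F$.
\end{lemm}

\begin{proof}
We follow Schanuel \cite{Sch}, keeping track of $g$. The sum and the integral are both $O(1)$, so we may assume that $Q$ is large and $N\mathfrak n\leq Q^{1/8}$.

Let $F$ be a number field of degree $k$. For each ideal class, $g$ defines an $\cO_F$-lattice $\Lambda\subset(F\otimes\bR)^2$, which we scale to have covolume $1$. Points $y$ correspond to primitive vectors of these lattices modulo units. Choose a Lipschitz partition of unity for the action of the units. We then have to sum, over primitive $\xi\in\Lambda$, the product of $e^{-T}$, a Lipschitz function of $e^{-T/2k}\xi$ with bounded support, and a function of $\xi$ modulo $\mathfrak n\Lambda$. Detect primitivity by M\"obius inversion over ideals $\mathfrak d$, truncated at $N\mathfrak d\leq D=Q^{1/4}$. By reduction theory, $\mathfrak{dn}\Lambda$ has a fundamental domain of diameter $\ll(N(\mathfrak{dn})^2/m(g))^{1/2k}$. Hence the sums over its cosets may be replaced by integrals, with total error $O(Q^{-1/8k})$. For a function field we count instead the sections of the twists of a rank two bundle. Since $N(\mathfrak{dn})^2\leq Q^{3/4}$, the relevant $H^1$ vanishes, and Riemann--Roch gives the same replacement exactly.

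The truncation affects only vectors whose content $\mathfrak c$ has norm $>D$. It gives them a weight $\ll\min(D,(N\mathfrak c)^{1/2})$. Such a vector lies over a point $y$ with $H(g,y)\asymp e^T(N\mathfrak c)^{-2}$, so $N\mathfrak c\ll e^TQ^{-1/2}$. Each pair $(y,\mathfrak c)$ arises from $O(1)$ vectors. By Lemma~\ref{lemm:packing} the truncation error is $\ll D^{-1/2}+DQ^{-1/2}$.

Completing the sum over $\mathfrak d$ in the main term costs $O(1/D)$. In polar coordinates the result is $\int\varphi\,d\mu_g\,d\tau_{\bP^1}$ times a constant depending only on $F$. This constant is $\alpha(\bP^1)=1/2$, by Peyre's formula for $\bP^1$ \cite{Pey95,Pey12}.
\end{proof}

\section{Quartic del Pezzo surfaces}

\subsection{Markings and chambers}

The surface $X$ splits over a separable extension \cite{Coo}. We recall the standard description of $\Pic\overline X$ \cite{Man}. There are ten conic classes, in five complementary pairs with sum $-K_X$. Choose $C_1,\dots,C_5$, one from each pair, and put $D_i=-K_X-2C_i$. The $D_i$ are an orthogonal basis of $K_X^\perp\otimes\mathbb Q$, with $D_i^2=-4$. The Galois group permutes them with an even number of sign changes. The map
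\[
\ell\mapsto I(\ell)=\{i\mid\ell.C_i=1\}
\]
identifies the lines with the subsets of $\{1,\dots,5\}$ whose cardinality has one fixed parity. Lines whose subsets differ in two elements are disjoint. Comparing intersection numbers gives
\begin{equation}\label{eq:line}
4\ell=-K_X-\sum_{i=1}^5D_i+2\sum_{i\in I(\ell)}D_i.
\end{equation}

\begin{defi}
A \emph{marking} is a maximal Galois stable set $\Sigma$ of conic classes which contains no complementary pair.
\end{defi}

Number the classes so that $\Sigma=\{C_1,\dots,C_n\}$, and let $\mathcal A$ be the set of Galois orbits on $\{1,\dots,n\}$. For $i>n$ the class $D_i$ is conjugate to $-D_i$. Therefore
\[
D_a=\sum_{i\in a}D_i\quad(a\in\mathcal A),\qquad D_0=-K_X-\sum_{a\in\mathcal A}D_a
\]
form a basis of $(\Pic X)_{\mathbb Q}$, and $r=1+|\mathcal A|$. We use $t_0=D_0.\beta$ and $t_a=D_a.\beta$ as coordinates on $N_1(X)$. There are $2^{r-1}$ markings, obtained by replacing some orbits by their complements. This changes the signs of the corresponding $t_a$. So the \emph{chambers}
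\[
\mathsf C_\Sigma=\{\beta\in\Nef_1(X)\mid t_a\geq0\text{ for all }a\in\mathcal A\}
\]
cover the nef cone and have disjoint interiors.

If $n=0$ then $r=1$. If $n=1$ then both extremal contractions are conic bundles. In either case $X$ is minimal. Also $n\neq4$, because the number of sign changes is even. This leaves four types of marking:
\begin{center}
\begin{tabular}{ll}
I: $n=2$; & III: $n=5$ and all $|I(\ell)|$ are even;\\
II: $n=3$; & IV: $n=5$ and all $|I(\ell)|$ are odd.
\end{tabular}
\end{center}

In types I, II, III there are respectively $4,2,1$ lines orthogonal to $\Sigma$, and they are disjoint. Let $E$ be their sum. Let $\phi:X\to X_0$ contract it to a finite \'etale scheme $Z$. By \eqref{eq:line}, $D_0=(n-1)E$. In type IV we put $X_0=X$, $Z=\emptyset$, and $E=0$.

The lines generate the effective cone of $\overline X$. Viewing $\beta$ as a Galois invariant class, we have $4\ell.\beta=t_0+2\sum_a|I(\ell)\cap a|\,t_a/|a|$ by \eqref{eq:line}. Hence
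\begin{equation}\label{eq:chamber}
\mathsf C_\Sigma=\begin{cases}
\{t_0\geq0,\ t_a\geq0\}&\text{in types I--III},\\
\{t_a\geq0,\ t_a+|a|t_0/2\geq0\}&\text{in type IV}.
\end{cases}
\end{equation}

\subsection{Quotient models}

Let $F=\prod_{a\in\mathcal A}F_a$ be the \'etale algebra attached to the Galois set $\Sigma$. Put $Y=\Res_{F/K}\bP^1$, with geometric coordinates $y_1,\dots,y_n$. We now give a subgroup $G\subset\Res_{F/K}\PGL_2$, an open set $Y^s\subset Y$ whose complement has codimension at least $2$, and a $G$-torsor
\[
p:Y^s\to X_0.
\]

\subsubsection*{Type I}
Here $X_0$ is a form of $\bP^1\times\bP^1$ with a rational point, so $X_0=Y$. We take $G=1$.

\subsubsection*{Type II}
Here $X_0$ has degree $6$. It is rational, so it has a $K$-point off its lines. The split sextic surface is the quotient, by the diagonal action of $\bG_m$, of the set of points of $(\bP^1)^3$ with at most one coordinate $0$ and at most one coordinate $\infty$. Its automorphisms fixing the image of $(1,1,1)$ form the group $\mathfrak S_3\times\mathfrak S_2$. This group acts on $(\bP^1)^3$ by permutations and simultaneous inversion. Twisting gives $p$, with $G=\Res_{L/K}\bG_m/\bG_m\subset\PGL_2$ for a quadratic \'etale algebra $L$.

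\subsubsection*{Type III}
Here $X_0$ has degree $5$. The split quintic surface has automorphism group $\mathfrak S_5$. It is the quotient by $G=\PGL_2$ of the set of points of $(\bP^1)^5$ with no three coordinates equal. Twisting gives $p$, as in \cite{Sko}.

\subsubsection*{Type IV}
Contracting the lines $E_i$ with $I(E_i)=\{i\}$ gives $\bP^2$. Write this plane as $\bP(F/W)$ with $\dim_KW=2$, so that the five points are the images of the geometric idempotents. No three of them are collinear, so any two coordinates are independent on $W$. Let $G=\bG_m\ltimes W$ act by $y\mapsto t(y-u)$. Let $Y^s$ be the set where at most one coordinate is $\infty$ and no four coordinates agree with those of a point of $W$. On the part where only $y_i$ may be infinite, translate two other coordinates to zero. The remaining three lie in $\bP^1\times(\mathbf A^2\setminus0)$, whose quotient by $\bG_m$ is the blow-up of $\bP^2$ at the $i$-th point. These charts glue to give $p$.

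\medskip
Put $\widetilde Z=p^{-1}(Z)$ and $\widetilde U=p^{-1}(\phi(U))$. Let $T_a\in\Pic X_0$ be the descent of $\bigotimes_{i\in a}\operatorname{pr}_i^*T_{\bP^1}$. Since $X$ is del Pezzo, $Z$ avoids the lines of $X_0$, and no two of its points lie on one conic.

\begin{lemm}\label{lemm:models}
The following hold.
\begin{enumerate}
\item The map $p$ is surjective on $K_v$-points. Every $K$-point off the lines of $X_0$ lifts to $Y^s(K)$.
\item In types I--III, $Z$ is a single closed point and $G$ has no non-trivial character over $K$. If moreover $|\mathcal A|=1$, then no line of $X$ is defined over $K$, except $E$ in type III.
\item We have $D_a=\phi^*T_a-|a|E$.
\item The index $\iota$ of $\langle D_0,D_a\ (a\in\mathcal A)\rangle$ in $\Pic X$ is $2^{r-1}$ in types I and II, and $2^r$ in types III and IV.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) In types I and IV all $G$-torsors over fields are trivial. Consider a fiber over a point off the lines. In type II it is trivial over $F$, so its class is killed by $3$ as well as by $2$. In type III its conic has a divisor of degree $5$. In both cases the fiber is trivial. The images of the $K_v$-points of the twists of $Y^s$ are open and partition $X_0(K_v)$. So the dense set $p(Y^s(K_v))$ is closed.

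(2) The rank of $\Pic X$ is $|\mathcal A|$, plus the rank of the character group of $G$, plus the number of closed points of $Z$. It is also $1+|\mathcal A|$, which gives the first claim. If $|\mathcal A|=1$, a line over $K$ is orthogonal to $\Sigma$ or to the opposite marking. The latter is impossible in type III. In types I and II, apply the first claim to both markings.

(3) In types I--III, forgetting $y_i$ gives the conic bundle $C_i$, whose class on $X_0$ pulls back to $\bigotimes_{l\neq i}\operatorname{pr}_l^*\cO(1)$. So $-K_{X_0}-2C_i$ pulls back to $\operatorname{pr}_i^*\cO(2)$. By (2), $\Pic X_0\to\Pic Y$ is injective, and the claim follows. In type IV, let $\lambda$ be a general linear form on $F/W$ and $P$ the class of a line in $\bP^2$. The invariant section $\lambda\,\partial/\partial y_i$ has divisor $P-\sum_lE_l+2E_i$. This is $D_i$, because $C_i=P-E_i$.

(4) In types I--III we have $\Pic X=\Pic X_0\oplus\bZ E$, and the $T_a$ span $2\Pic Y$. In types II and III, a line bundle on $Y$ descends exactly when its total degree is even, so $\Pic X_0$ has index $2$ in $\Pic Y$. Now use $D_0=(n-1)E$. In type IV the classes $M=\sum_lE_l-P$ and $E_a=\sum_{i\in a}E_i$ form a basis, with $D_0=2M$ and $D_a=2E_a-|a|M$.
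\end{proof}

\section{Rational points and lattices}

Fix a marking and an adelic metric on $-K_{X_0}$, with height $H_0$. In type IV we use the given metric. Choose a finite non-empty set $S$ of places, containing the infinite ones, with three properties:
\begin{itemize}
\item the data of Section~3 spread out over the $S$-integers, with the same description in every fiber;
\item outside $S$ all metrics come from these models; and
\item $G(\bA)=\big(G(K_S)\times\prod_{v\notin S}G(\cO_v)\big)G(K)$, where $K_S=\prod_{v\in S}K_v$.
\end{itemize}
For $v\notin S$, Lang's theorem and Hensel's lemma give $X_0(K_v)=G(\cO_v)\backslash Y^s(\cO_v)$. For local functions such as $\theta_v$ below, we write $\theta_S$ for the product over $S$ and $\theta$ for the product over all places.

\subsection{Unfolding}

For $g\in\PGL_2(\bA_F)$ and $y\in Y(K)$, let $H_a(g,y)$ and $m_a(g)$ be the quantities of Section~2 for the factor $F_a$. Put
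\[
H_Y(g,y)=\prod_aH_a(g,y),\qquad J_v(g,y)=\prod_{i=1}^nj_v(g_i,y_i).
\]
Give the canonical bundle of $Y$ the product metric. Then $J_v(g,\cdot)$ is the Jacobian of $g$ for $\omega_{Y,v}$, and $\tau_Y$ is the product of the Tamagawa measures of the lines $\bP^1_{F_a}$.

Let $dg$ be the left invariant Tamagawa measure on $G(\bA)$, factored so that $G(\cO_v)$ has volume $1$ for $v\notin S$. Put $\Delta_v(g)=|t|_v^2$ in type IV and $\Delta_v=1$ otherwise. Then $\Delta\,dg$ is right invariant. In types I, II, III the volume $\tau(G)$ of $[G]=G(\bA)/G(K)$ is $1,2,2$ \cite{Weil,Oes}. In type IV the image of $dg$ under $\log|t|:[G]\to\bR$ is Lebesgue measure, or $\log q$ times the counting measure on $(\log q)\bZ$.

Contraction with a basis of $\operatorname{Lie}G$ identifies the canonical bundle of $Y^s$ with the pullback of that of $X_0$. Let $\Xi_v$ be the metric of $Y$ divided by the metric of $X_0$ under this identification. It equals $1$ on $Y^s(\cO_v)$ for $v\notin S$. The measure $\Xi_v\omega_{Y,v}$ is the product of $\omega_{X_0,v}$ and a right Haar measure along the fibers. Hence
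\begin{equation}\label{eq:Xi}
\Xi_v(gy)=\Xi_v(y)\frac{\Delta_v(g)}{J_v(g,y)},\qquad
H_0(p(y))=\frac{\Delta(g)H_Y(g,y)}{\Xi(gy)},
\end{equation}
the latter for $g\in G(\bA)$ and $y\in Y^s(K)$.

Choose continuous compactly supported functions $\Psi_v\geq0$ on $Y^s(K_v)$ with
\[
\int_{G(K_v)}\Psi_v(gy)\Delta_v(g)\,dg=1\quad\text{for all }y.
\]
This is possible because $X_0(K_v)$ is compact. For $v\notin S$ take the indicator function of $Y^s(\cO_v)$. By Lemma~\ref{lemm:models}(1), for any function $f\geq0$,
\begin{equation}\label{eq:unfold}
\sum_{x\in U(K)}f(x)=\int_{[G]}\sum_{y\in\widetilde U(K)}f(p(y))\Psi(gy)\Delta(g)\,dg.
\end{equation}
The rational Galois representation $\Pic\overline X_0$ is the sum of $\Pic\overline Y$ and the character group of $\overline G$. So the convergence factors match, and
\begin{equation}\label{eq:tamagawa}
p_*(\Psi\,\Xi\,\tau_Y)=\tau_{X_0}.
\end{equation}

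\subsection{Contact with the exceptional divisor}

Let $\theta_v$ be the norm of the Jacobian of $\phi$. It is comparable to the distance to $Z$, and it is $1$ in type IV. Off $E$ we have
\[
H=\theta H_0,\qquad\omega_{X,v}=\theta_v^{-1}\omega_{X_0,v}.
\]
For $v\notin S$, a point $x\in X_0(K_v)\setminus Z$ is congruent to at most one $z_v\in Z(K_v)$. If $e_v$ is the order of this congruence, then $\theta_v(x)=q_v^{-e_v}$.

A \emph{contact divisor} is a finite formal sum $w=\sum_{v\notin S}e_vz_v$ with $e_v\geq0$ and $z_v\in Z(K_v)$. Its norm is $|w|=\prod q_v^{e_v}$, and $v\mid w$ means $e_v>0$. Each $x\in X_0(K)\setminus Z$ has a contact divisor $w(x)$. In type IV only $w=0$ occurs.

For $v\mid w$, the points of $Y^s(\cO_v)$ whose image is congruent to $z_v$ to order at least $e_v$ form $\#G(\cO_v/v^{e_v})$ balls of radius $q_v^{-e_v}$. Their centers may be taken in $\widetilde Z(\cO_v)$. Choose one such ball for every $v\mid w$. Fix $b\in\PGL_2(\bA_F)$ which expands these balls in all coordinates, with $b_v=1$ elsewhere. Let $\mathcal B(w)$ be the set of elements so obtained, one for each choice of balls. Contact divisors are ideals, or effective divisors, of the residue field $K_Z$ of $Z$, and $\#\mathcal B(w)\leq|w|^{n-2}\prod_{v\mid w}(1+1/q_v)$. Therefore
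\begin{equation}\label{eq:balls}
\sum_{|w|\leq R}\#\mathcal B(w)\ll R^{n-1}.
\end{equation}

For $v\notin S$, let $\Omega_v(b)$ be the set of $y\in Y^s(\cO_v)$ with $\theta_v(p(y))=q_v^{-e_v}$ which, if $v\mid w$, lie in the chosen ball. Call a triple $(g,b,y)$ \emph{exact} if $y\in\widetilde U(K)$ and $g_vy\in\Omega_v(b)$ for all $v\notin S$. If $y\in\widetilde U(K)$ and $\Psi(gy)\neq0$, precisely one $b$ makes the triple exact. Define $\bt(g,b,y)\in N_1(X)$ by its coordinates
\[
t_0(g,b)=\log\big(\Delta(g)|w|^{n-1}\big),\qquad t_a(g,b,y)=\log H_a(bg,y).
\]
When $gy$ lies in all the chosen balls, \eqref{eq:expand} gives $H_a(bg,y)=|w|^{-|a|}H_a(g,y)$. For an exact triple with $x=p(y)$, it follows from \eqref{eq:Xi} and Lemma~\ref{lemm:models}(3) that
\begin{equation}\label{eq:exact}
\frac{\Delta(g)}{H(x)}=\frac{\Xi_S(gy)}{\theta_S(x)}\cdot\frac{|w|^{1-n}}{H_Y(bg,y)},\qquad
\bh(x)=\bt(g,b,y)+\kappa((gy)_S).
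\end{equation}
Here $\kappa$ is a continuous function on $(Y^s\setminus\widetilde Z)(K_S)$, given by logarithms of ratios of metrics. For function fields its coordinates lie in $(\log q)\bZ$.

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
For $\beta\in N_1(X)$, the number of $x\in U(K)$ with $\|\bh(x)-\beta\|\leq1$ is $O(e^{-K_X.\beta})$. It is zero unless $\beta$ is within bounded distance of $\Nef_1(X)$. If $\beta$ is within bounded distance of $\mathsf C_\Sigma$, the number of such $x$ with $\theta_S(x)\leq\delta$ is $O(\delta^{1/2}e^{-K_X.\beta})$.
\end{prop}

\begin{proof}
The height attached to a Galois orbit of lines is bounded below on $U(K)$. This gives the second claim. The chambers cover the nef cone and $\theta_S$ is bounded, so it suffices to prove the third. Write $\beta=(t_0,t_a)$. Then $e^{t_a}\gg1$ and $-K_X.\beta=t_0+\sum_a t_a$. We apply \eqref{eq:unfold}.

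In type IV, a non-zero term has $\Delta(g)\asymp e^{t_0}$ and $H_a(g,y)\asymp e^{t_a}$. These $g$ form a subset of $[G]$ of volume $O(1)$. For each of them Lemma~\ref{lemm:packing} allows $O(\prod_ae^{t_a})$ points $y$. This proves the claim, as $\theta_S=1$.

In types I--III, sort the points $x$ by powers $\rho_v\leq1$ of $q_v$ with $\theta_v(x)\asymp\rho_v$ for $v\in S$. Put $\rho=\prod_{v\in S}\rho_v$ and $w=w(x)$. Since $D_0=(n-1)E$ and $D_a=\phi^*T_a-|a|E$, a non-zero term has
\[
(|w|/\rho)^{n-1}\asymp e^{t_0},\qquad H_a(g,y)\asymp e^{t_a}(|w|/\rho)^{|a|}.
\]
For $v\in S$, the point $g_vy$ lies in a fixed compact set, and within $O(\rho_v)$ of the manifold $\widetilde Z(K_v)$ if $\rho_v$ is small. So it lies in one of $O(\rho_v^{2-n})$ fixed balls of radius $\rho_v$. By \eqref{eq:balls}, the number of choices of $w$ and of balls at all places is
\[
\ll\rho^{2-n}\cdot\rho^{n-1}e^{t_0}=\rho\,e^{t_0}.
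\]
If $b'$ expands the chosen balls, then $H_a(b'g,y)\ll e^{t_a}$. So there are $O(\prod_ae^{t_a})$ points $y$, uniformly in $g$. Finally, $[G]$ has finite volume, and the sum of $\rho$ over all $(\rho_v)$ with $\rho\ll\delta$ is $O(\delta^{1/2})$.
\end{proof}

In particular, for $B\geq2$,
\begin{equation}\label{eq:linear}
\#\{x\in U(K)\mid H(x)\leq B\}\ll B(\log B)^{r-1}.
\end{equation}

\section{Short vectors}

\subsection{Orbital integrals}

\begin{lemm}\label{lemm:orbital}
For $3/5\leq s\leq1$ put
\[
O_v(y)=\int_{G(K_v)}\big(J_v(g,y)/\Delta_v(g)\big)^s\Delta_v(g)\,dg.
\]
For $v\in S$ this is bounded on compact subsets of $Y^s(K_v)$. For $v\notin S$ and $y\in Y^s(\cO_v)$ it is $1+O(q_v^{-s})$. If moreover the reduction of $p(y)$ lies on no line of $X_0$, it is $1+O(q_v^{-3s})$.
\end{lemm}

\begin{proof}
We treat $v\notin S$. For $v\in S$ the same estimates hold, with ``congruent'' read as ``within a small fixed distance'' and ``integral'' read as ``bounded''. The subgroup $G(\cO_v)$ contributes $1$. Below, $\rho$ and $\lambda$ run over powers of $q_v$. There is nothing to prove in type I.

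In type II we may assume that $G$ splits at $v$. An element outside $G(\cO_v)$ expands a ball of radius $\rho<1$ around one of the two fixed points. At most one $y_i$ is congruent to this point, and none is if we are off the lines. By \eqref{eq:expand}, $J_v\leq\rho$ in general and $J_v\leq\rho^3$ off the lines. Now sum over $\rho$.

In type III we allow $k$ coordinates, at most $c$ of which are congruent to any one point. By the Cartan decomposition, \eqref{eq:expand}, and H\"older's inequality, the complement of $G(\cO_v)$ contributes
\begin{equation}\label{eq:cartan}
\ll\sum_{\rho<1}\rho^{ks-1}\int_{\bP^1(K_v)}\prod_{i=1}^k\max(\rho,d_v(y_i,u))^{-2s}\,du
\ll\sum_{\rho<1}\rho^{(k-2c)s}.
\end{equation}
Take $k=5$, with $c=2$ in general and $c=1$ off the lines.

In type IV write $gy=t(y-u)$ and $\rho=|t|_v^{-1}$. Then
\[
O_v(y)=\sum_\rho\rho^{7s-2}\int_{W(K_v)}\prod_ik_i^{2s}\,du,\qquad
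k_i=\frac{\max(1,|y_i|)}{\max(\rho,|y_i-u_i|)},
\]
where $k_i=1$ if $y_i=\infty$. Any two coordinates are independent on $W$. So the conditions $|u_i-z|\leq\sigma$ and $|u_l-z'|\leq\sigma'$ define a set of volume $O(\sigma\sigma')$. For $\gamma\geq6/5$ it follows that
\begin{equation}\label{eq:two}
\int\big(\max(\rho,|u_i-z|)\max(\rho,|u_l-z'|)\big)^{-\gamma}du\ll\rho^{2-2\gamma}.
\end{equation}
First let $\rho<1$ and $\|u\|\leq1$. At most $c$ of the $k_i$ exceed $1$, with $c=3$ in general and $c=2$ off the lines. By H\"older's inequality and \eqref{eq:two} with $\gamma=cs$, this region contributes $\ll\sum_{\rho<1}\rho^{(7-2c)s}$.

Next let $\lambda=\max(\rho,\|u\|)>1$. We may assume that $y_2,\dots,y_5$ are integral. At least three of $k_2,\dots,k_5$ equal $1/\lambda$. Also $k_1\leq\lambda/\max(\rho,|u_1-z|)$, where $z=y_1$ if $|y_1|\leq\lambda$ and $z=0$ otherwise. By \eqref{eq:two}, the pair $(\rho,\lambda)$ contributes $O(\rho^{3s}\lambda^{-4s})$. Off the lines $y_1$ is integral too, and this improves to $O(\rho^{3s}\lambda^{-6s})$. Summing over $\rho\leq\lambda$ and $\lambda>1$ completes the proof.
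\end{proof}

We record three consequences. For $v\notin S$ the integrand is constant on each coset $G(\cO_v)g$, and this coset has volume $1$ for $\Delta_v\,dg$. Taking $s=1$ and using \eqref{eq:Xi}, we get
\begin{equation}\label{eq:drop}
\Xi_v(y)\gg q_v\quad\text{for }v\notin S\text{ and }y\in Y^s(K_v)\setminus Y^s(\cO_v).
\end{equation}
Next, let $y\in Y^s(K)$ be such that $x=p(y)$ is off the lines of $X_0$. Translate $y$ into the support of $\Psi$, multiply the local estimates, and apply the divisor bound to the places where $x$ reduces to a line. This gives
\begin{equation}\label{eq:global}
\int_{G(\bA)}\big(\Delta(g)H_Y(g,y)\big)^{-s}\Delta(g)\,dg\ll H_0(x)^{-s+\epsilon}\qquad(3/5\leq s\leq1).
\end{equation}
Finally, in type III let $|a|\in\{4,5\}$, and let $\zeta\in\bP^1(F_a)$ have distinct conjugates. Apply \eqref{eq:cartan} with $k=|a|$, $c=1$, and $s=3/|a|$. Since $(k-2)s>1$,
\begin{equation}\label{eq:oneorbit}
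\int_{G(\bA)}H_a(g,\zeta)^{-3/|a|}\,dg<\infty.
\end{equation}

\subsection{Most lattices have no very short vector}

Define a measure $\nu$ on pairs $(g,b)$ by
\[
\int f\,d\nu=\int_{[G]}\sum_w|w|^{1-n}\sum_{b\in\mathcal B(w)}f(g,b)\,dg.
\]
Fix $c\geq1$, and let $\nu_t$ be the restriction of $\nu$ to $|t_0(g,b)-t|\leq c$. Its mass is $O(1)$, by \eqref{eq:balls} and the description of $[G]$.

\begin{prop}\label{prop:short}
Fix $\delta>0$ and $a\in\mathcal A$. As $h\to\infty$, uniformly for $|t|\ll h$,
\[
\nu_t\big\{(g,b)\mid m_a(bg)<e^{-\delta h}\min(1,e^{|a|t/2})\big\}=o(1).
\]
\end{prop}

\begin{proof}[Proof in types I--III]
At the cost of an arbitrarily small mass, restrict $g$ to a compact subset $\mathcal K$ of $G(K_S)\times\prod_{v\notin S}G(\cO_v)$. If $y\in\bP^1(F_a)$ has $H_a(bg,y)\leq1$, then $H_a(1,y)\leq e^{O(h)}$. We split these $y$ into at most three sets. For each set we find a fixed $s>0$ such that
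\begin{equation}\label{eq:moment}
\int_{\mathcal K}\sum_y\sum_{|w|\leq e^{O(h)}}|w|^{1-n}\sum_{b\in\mathcal B(w)}H_a(bg,y)^{-s}\,dg\leq e^{o(h)}.
\end{equation}
Markov's inequality then gives the proposition.

Fix $v\notin S$, a point $z\in Z(K_v)$, and a radius $\rho<1$. Let $\zeta$ be uniformly distributed in the $G(\cO_v)$-orbit over $z$, and put
\[
j_i=\rho/\max(\rho,d_v(g_vy_i,\zeta_i))^2\qquad(i\in a).
\]
By \eqref{eq:expand}, the sum over $w$ and $b$ in \eqref{eq:moment} is at most
\[
H_a(g,y)^{-s}\prod_{v\notin S,\ q_v\leq e^{O(h)}}M_v,\qquad
M_v=1+2\sum_z\sum_{\rho<1}\rho\ \mathbb E\prod_{i\in a}j_i^s.
\]
We claim that
\begin{equation}\label{eq:independent}
\mathbb E\prod_{i\in I}j_i\ll1\quad\text{if }I\subset a\text{ and }|I|\leq n-2.
\end{equation}
Indeed, $Z$ avoids the lines of $X_0$ modulo $v$. So the coordinates of $\zeta$ modulo $v$ are not fixed by $G$ in type II, and are distinct in type III. Fixing $k\leq n-2$ of them therefore imposes $k$ independent conditions on $G$ and on its Lie algebra. The event that $d_v(g_vy_i,\zeta_i)\leq\sigma_i$ for all $i\in I$ is empty or a coset of a subgroup of $G(\cO_v)$. Computing its index along the congruence filtration shows that it has probability $O(\prod_{i\in I}\sigma_i)$. Summing over $\sigma_i\geq\rho$ proves \eqref{eq:independent}.

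For $n\geq3$, H\"older's inequality and \eqref{eq:independent} give $M_v=1+O(1/q_v)$, and hence
\begin{equation}\label{eq:holder}
\prod_vM_v\leq h^{O(1)},\quad\text{for }s=\min\big(1,(n-2)/|a|\big).
\end{equation}

\emph{Case 1: $|a|\leq n-2$.} Take $s=1$. Then \eqref{eq:moment} follows from \eqref{eq:holder} and Lemma~\ref{lemm:packing}.

For the other cases put $\sigma_v=\min_{\zeta\in\widetilde Z(\cO_v)}\max_{i\in a}d_v(g_vy_i,\zeta_i)$, with $\sigma_v=1$ if there is no $\zeta$. For every $\zeta$, some index $i$ has $j_i\leq\rho/\max(\rho,\sigma_v)^2$. Let $V$ be the closure of the image of $\widetilde Z$ in $\Res_{F_a/K}\bP^1$.

\emph{Case 2: $|a|=n-1$ and $y\notin V$.} Take $s=1$ and apply \eqref{eq:independent} to the remaining $n-2$ indices. We find that $M_v-1\ll\sum_{\rho<1}\rho^2/\max(\rho,\sigma_v)^2$. So $M_v=1+O(q_v^{-2})$ if $\sigma_v=1$, and $M_v\ll\log_{q_v}(1/\sigma_v)$ otherwise. Some equation of $V$ does not vanish at $y$, so $\prod_v\sigma_v^{-1}\leq e^{O(h)}$. The divisor bound gives $\prod_vM_v\leq e^{o(h)}$, and Lemma~\ref{lemm:packing} again gives \eqref{eq:moment}.

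\emph{Case 3: $|a|=n$ and $y\notin V$.} Now $F$ is a field. In type II no coordinate of $y$ is fixed by $G$, because $L\not\subset F$. In type III the coordinates are distinct, because $V$ contains the diagonal. So $x=p(y)$ is defined, and is off $Z$ and the lines of $X_0$. Take $s=1$ and bound one further $j_i$ by $1/\rho$. This gives $M_v-1\ll\sum_{\rho<1}\rho/\max(\rho,\sigma_v)^2$. Since $\sigma_v\geq\theta_v(x)$, we obtain
\[
\prod_vM_v\leq e^{o(h)}|w(x)|\ll e^{o(h)}H_0(x)/H(x).
\]
Group the points $y$ into $G(K)$-orbits and use \eqref{eq:global}. The left side of \eqref{eq:moment} is then at most
\[
e^{o(h)}\sum_{x\in(X\setminus E)(K),\ H(x)\leq e^{O(h)}}H(x)^{-1}.
\]
By Lemma~\ref{lemm:models}(2), only finitely many of these points lie outside $U$. So \eqref{eq:moment} follows from \eqref{eq:linear}.

\emph{Case 4: $|a|\geq n-1$ and $y\in V(K)$.} In type I, $V$ consists of four conjugate points. In type II it consists of two conjugate curves, which meet only in two conjugate fixed points of $G$. So we are in type III. There $V$ is the union of the free orbit of a point $\zeta\in\bP^1(F_a)$ and of configurations with at least three equal coordinates. The Galois group is transitive on $a$, so $V(K)=G(K)\zeta\cup\bP^1(K)$. Take $s=3/|a|$ and use \eqref{eq:holder}. The sum over $G(K)\zeta$ is bounded by \eqref{eq:oneorbit}. On $\bP^1(K)$ the function $H_a^s$ is comparable to the cube of the anticanonical height over $K$, so that sum converges too.
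\end{proof}

\begin{proof}[Proof in type IV]
Fix $v\notin S$ which splits completely in $F$ and has $q_v>5$. Up to a factor in a compact set, $g$ is a translation by $u\in W(\bA)$ followed by a dilation by some $\xi\in K_v^\times$ with $|\xi|_v^2\asymp e^t$. Here $u$ is uniformly distributed in a bounded fundamental domain for $W(K)$. If $|\xi|_v\leq1$, then $m_a(g)\gg|\xi|_v^{|a|}$ and there is nothing to prove.

Let $|\xi|_v>1$. Choose $u_0\in W(\cO_v)$ whose coordinates are units. For $\lambda\in\cO_v$ let $g_\lambda$ be the map $y\mapsto\xi(y+u+\lambda u_0)$. For $y\in\bP^1(F_a)$, the function $f_y(\lambda)=H_a(g_\lambda,y)$ is a constant times the norm of a polynomial vector of degree at most $10$. Some $\lambda$ makes all coordinates of $y+u+\lambda u_0$ of absolute value $\geq1$ at $v$, and for this $\lambda$ the dilation increases the height. So $\sup f_y\geq c_0$ for a constant $c_0>0$.

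By Lemma~\ref{lemm:packing} we may take $c_0$ so small that the sets $\{f_y<c_0\}$ are pairwise disjoint. Decompose each of them into maximal discs $D$. On the next larger disc $f_y$ reaches $c_0$, so Lagrange interpolation gives
\[
\vol\{\lambda\in D\mid f_y(\lambda)<\eta\}\ll\eta^{1/10}\vol D.
\]
Summing over the disjoint discs, the set of $\lambda$ with $m_a(g_\lambda)<\eta$ has volume $O(\eta^{1/10})$. Take $\eta\asymp e^{-\delta h}$ and average over $u$.
\end{proof}

\section{The sieve}

We call a measure on $N_1(X)$ \emph{periodic} if it is invariant under a lattice of full rank. It then has a mean density with respect to Lebesgue measure.

\begin{theo}\label{theo:sieve}
For each marking $\Sigma$ there is a periodic measure $\mu_\Sigma$ on $N_1(X)$, of mean density $\tau(X)$, with the following property. Let $\psi$ be continuous with compact support, and let $\mathsf C$ be a closed cone such that $\mathsf C\setminus0$ lies in the interior of $\mathsf C_\Sigma$. Then, as $\beta\to\infty$ in $\mathsf C$,
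\[
\sum_{x\in U(K)}\frac{\psi(\bh(x)-\beta)}{H(x)}=\int\psi(\gamma-\beta)\,d\mu_\Sigma(\gamma)+o(1).
\]
For number fields $\mu_\Sigma$ is $\tau(X)$ times Lebesgue measure. For function fields it is supported on $(\log q)N_1(X)_{\bZ}$. It is invariant under this lattice if the Picard rank is unchanged by constant field extension.
\end{theo}

The rest of this section is the proof. We may assume that $\psi\geq0$. Write $\beta=(t_0,t_a)$ and $h=-K_X.\beta$. By \eqref{eq:chamber} there is $\delta>0$ such that
\[
t_a+\min(0,|a|t_0/2)\geq2\delta h\quad\text{for all }a,
\]
and $t_0\geq\delta h$ in types I--III.

\subsection{Reduction to a lattice count}

Insert a continuous factor $f:X(K_S)\to[0,1]$ which vanishes where $\theta_S\leq\delta'/2$ and equals $1$ where $\theta_S\geq\delta'$. By Proposition~\ref{prop:upper} this changes the sum by $O(\delta'^{1/2})$. We will let $\delta'\to0$ at the end. By \eqref{eq:unfold} and \eqref{eq:exact}, the new sum is
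\begin{equation}\label{eq:N}
\mathcal N=\int\sum_{y:\ (g,b,y)\text{ exact}}\frac{\varphi(\bt(g,b,y)-\beta,(gy)_S)}{H_Y(bg,y)}\,d\nu(g,b),
\end{equation}
where
\[
\varphi(\bt,y)=\psi(\bt+\kappa(y))\,\Psi_S(y)\,\Xi_S(y)\,(f/\theta_S)(p(y)).
\]
This function is continuous, with compact support in $N_1(X)\times(Y^s\setminus\widetilde Z)(K_S)$. We extend it by zero to $N_1(X)\times Y(K_S)$.

For fixed $(g,b)$, the \emph{weight} of a subset of $Y(K)$ is the sum over that subset of the summand in \eqref{eq:N}. By Lemma~\ref{lemm:packing}, all of $Y(K)$ has weight $O(1)$. By Proposition~\ref{prop:short} we may therefore discard all pairs except those with
\[
m_a(bg)e^{t_a}\geq e^{\delta h}\quad\text{for all }a.
\]
For these pairs, apply Lemma~\ref{lemm:schanuel} to each factor $F_a$, one residue class at a time. We obtain $A,\eta>0$ such that, for $v\notin S$ and $\Omega\subset Y(k_v)$,
\begin{equation}\label{eq:oneprime}
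\text{weight of }\{y\mid bgy\bmod v\in\Omega\}\ll\frac{\#\Omega}{\#Y(k_v)}+q_v^Ae^{-\eta h}.
\end{equation}

The set $b_v\Omega_v(b)$ is defined modulo $v$. If $v\nmid w$, its complement reduces into $(Y\setminus Y^s)\cup\widetilde Z$ and has density $O(q_v^{-2})$. If $v\mid w$, then $b_v$ maps the ball onto the points with integral coordinates. Since $p$ is smooth, contact of higher order defines an affine subspace of codimension $2$ modulo $v$. So the complement has density $O(q_v^{-1})$.

\subsection{Removing the large places}

Put $M_0=h(\log h)^{-1/2}$ and $M=e^{\eta h/(A+2)}$. We show that replacing exactness by the conditions
\begin{equation}\label{eq:small}
g_vy\in\Omega_v(b)\quad\text{for }v\notin S,\ q_v\leq M_0
\end{equation}
changes $\mathcal N$ by $o(1)$. There are four kinds of extra points.

\emph{Points outside $\widetilde U$.} Choose $v\nmid w$ with $h^2\leq q_v\leq h^3$. The proper closed set $Y\setminus\widetilde U$ is $G$-stable, so these points have weight $o(1)$ by \eqref{eq:oneprime}.

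\emph{Failure at a place with $M_0<q_v\leq M$.} Only $O(h/\log h)$ places with $q_v>M_0$ divide $w$. Hence
\begin{equation}\label{eq:tail}
\sum_{q_v>M_0}q_v^{-2}+\sum_{v\mid w,\ q_v>M_0}q_v^{-1}=o(1).
\end{equation}
By \eqref{eq:oneprime} and the choice of $M$, these points have weight $o(1)$.

\emph{Points outside the ball at some $v\mid w$ with $q_v>M$.} Then $bgy$ is congruent to $\infty$ at a place of some $F_a$ above $v$. Expanding this residue class divides $H_a$ by at least $q_v$. By Lemma~\ref{lemm:packing} the weight is $O(1/M+e^{-t_a})$. There are $O(h)$ such places, so the total is $o(1)$.

\emph{The remaining points.} Here $x=p(y)\in U(K)$, and $gy$ lies in all the chosen balls, so $w\leq w(x)$. Also $\Delta(g)H_Y(g,y)\asymp e^h|w|$. By \eqref{eq:Xi},
\[
H(x)\asymp e^h\,\frac{|w|}{|w(x)|}\prod_{v\notin S}\Xi_v(g_vy)^{-1}.
\]
Exactness fails at some place with $q_v>M$, and at no smaller place. At such a place either $w(x)$ exceeds $w$, or \eqref{eq:drop} applies. So $H(x)\ll e^h/M$. Given $x$, there are $e^{o(h)}$ choices of $w$, and $b$ is determined by $g$, $w$, and $y$. Each triple contributes $O(e^{-h}\Delta(g))\,dg$, and
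\[
\Delta(g)H_Y(g,y)\ll e^hH_0(x)/H(x).
\]
Unfold, and use \eqref{eq:global} with $s=3/4$ and then \eqref{eq:linear}. The total contribution is
\[
\ll e^{-h+o(h)}\sum_{x\in U(K),\ H(x)\ll e^h/M}\big(e^h/H(x)\big)^{3/4}\ll e^{o(h)}M^{-1/4}=o(1).
\]

\subsection{The main term}

The conditions \eqref{eq:small} on $bgy$ have modulus of norm $e^{O(M_0)}=e^{o(h)}$. Approximate $\varphi$ uniformly by finite sums of products of functions allowed in Lemma~\ref{lemm:schanuel}. The error is controlled by Lemma~\ref{lemm:packing}. Lemma~\ref{lemm:schanuel} then replaces the sum over $y$ by $2^{1-r}$ times an integral against $\mu_{bg}\otimes\tau_Y$, where $\mu_{bg}$ is the product over $a$ of the measures of that lemma. In this integral we restore the conditions at all $v\notin S$, using \eqref{eq:tail}, and we restore the discarded pairs. All of this costs $o(1)$.

On the chosen balls $b$ has Jacobian $|w|^n$, and $\mu_{bg}=:\mu_{g,|w|}$ depends on $b$ only through $|w|$. As $b$ runs over $\mathcal B(w)$, the sets $\prod_{v\notin S}\Omega_v(b)$ partition the points of $\prod_{v\notin S}Y^s(\cO_v)$ with contact divisor $w$. Let $P(w)$ be the probability that a point of $\prod_{v\notin S}X_0(K_v)$ has contact divisor $w$. We obtain
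\begin{equation}\label{eq:mainterm}
\mathcal N=\int_{Y^s(\bA)}\frac{f\,\Psi\,\Xi}{\theta_S}\left(\int\psi(\bt+\kappa(y_S)-\beta)\,d\mu(\bt)\right)d\tau_Y(y)+o(1),
\end{equation}
where, writing $[t]$ for the unit mass at $t$,
\[
\mu=2^{1-r}\int_{[G]}\sum_w|w|P(w)\,\big[\log(\Delta(g)|w|^{n-1})\big]\otimes\mu_{g,|w|}\,dg.
\]

Consider types I--III. For $e\geq1$, contact of order at least $e$ at $v$ has probability $\#Z(k_v)q_v^{2-2e}/\#X_0(k_v)$. Hence
\[
\sum_wP(w)|w|^{1-s}=\prod_{v\notin S}\mathbb E\big[\theta_v^{s-1}\big]
\]
is $\zeta_{K_Z}(1+s)$ times a Dirichlet series which converges absolutely for $\operatorname{Re}s>-1/2$. Let $c_Z$ be its residue at $s=0$. We have $L(s,\Pic\overline X)=L(s,\Pic\overline X_0)\zeta_{K_Z}(s)$ and $\omega_{X,v}=\theta_v^{-1}\omega_{X_0,v}$. Together with \eqref{eq:tamagawa}, this gives
\begin{equation}\label{eq:constant}
c_Z\int\frac{f\,\Psi\,\Xi}{\theta_S}\,d\tau_Y=\int f\,d\tau_X.
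\end{equation}
In type IV, \eqref{eq:constant} holds with $c_Z=1$.

In types I--III we now use the classical count of ideals, or effective divisors, of $K_Z$. It shows that near $+\infty$ the measure $\sum_w|w|P(w)[\log|w|]$ is asymptotic to a measure of mean density $c_Z$. For number fields this is a multiple of Lebesgue measure. For function fields it is supported on $(\log q)\bZ$ and has period $\log q_{K_Z}$. Since $t_0\to\infty$, we may replace $\mu$ in \eqref{eq:mainterm} by a periodic measure $\mu_\infty$. In type IV, $\mu_\infty=\mu$ is already periodic.

With respect to $dt_0\prod_adt_a$, the mean density of $\mu_\infty$ is
\[
2^{1-r}\tau(G)c_Z/(n-1)\quad\text{in types I--III},\qquad 2^{-r}\quad\text{in type IV}.
\]
By Lemma~\ref{lemm:models}(4) this equals $c_Z/\iota$ in every type. The normalized Lebesgue measure on $N_1(X)$ is $\iota^{-1}dt_0\prod_adt_a$. So, by \eqref{eq:constant}, the main term of \eqref{eq:mainterm} is the integral of $\psi(\cdot-\beta)$ against a periodic measure of mean density $\int f\,d\tau_X$. Its period lattice does not depend on $f$. Letting $f$ increase to $1$ off $E$ gives $\mu_\Sigma$ and the asymptotic formula. For number fields all these measures are multiples of Lebesgue measure.

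Finally, let $K$ be a function field. Since $\bh$ takes values in $(\log q)N_1(X)_{\bZ}$, the periodic measure $\mu_\Sigma$ is supported there. Suppose that the Picard rank is unchanged by constant field extension. Then $F_a$, $K_Z$, and $L$ all have constant field $\mathbb F_q$. In units of $\log q$, the measure $\mu_\infty$ is invariant under the following translations:
\begin{itemize}
\item adding $2$ to one coordinate $t_a$;
\item $(n-1,(-|a|)_a)$ in types I--III, which comes from multiplying $|w|$ by $q$;
\item $(0,(|a|)_a)$ in types II and III, which comes from left translation by an element of $G(\bA)$ whose determinant has odd degree;
\item $(2,(|a|)_a)$ in type IV, which comes from a dilation of norm $q$.
\end{itemize}
These generate a lattice of index $\iota$ in $\bZ^r$. It preserves the support of $\mu_\Sigma$, so it lies in $N_1(X)_{\bZ}$, which also has index $\iota$. The two lattices are therefore equal. This proves Theorem~\ref{theo:sieve}. \qed

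\section{Main results}

\begin{proof}[Proof of Theorem~\ref{theo:allheights}]
The upper bound is Proposition~\ref{prop:upper}. The hyperplanes are $\{t_a=0\}$ for $a\in\mathcal A$. Apply Theorem~\ref{theo:sieve} with $\psi$ supported near $0$. Each $\mu_\Sigma$ gives mass $(\log q)^r\tau(X)=\tau_q(X)$ to every point of $(\log q)N_1(X)_{\bZ}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Inside each open chamber choose a closed polyhedral cone, so that these cones fill all but a proportion $\epsilon$ of the slice $\{-K_X.\beta=1\}$ of the nef cone. By Proposition~\ref{prop:upper}, for large $B$ there are $O(\epsilon B(\log B)^{r-1})$ points of $U(K)$ with $H(x)\leq B$ and $\bh(x)$ outside these cones.

Let $K$ be a number field. By Theorem~\ref{theo:sieve}, the translates of $\sum_xH(x)^{-1}[\bh(x)]$ along the chosen cones converge vaguely to $\tau(X)$ times Lebesgue measure. We may therefore test them against $e^{-K_X.\gamma}$ on a fixed box with one face parallel to $\{-K_X.\gamma=0\}$. Tile the half-space $\{-K_X.\gamma\leq\log B\}$ by translates of this box, sum, and let $\epsilon\to0$. The number of points is asymptotic to
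\[
\tau(X)\int_{\gamma\in\Nef_1(X),\ -K_X.\gamma\leq\log B}e^{-K_X.\gamma}\,d\gamma\sim\alpha(X)\tau(X)B(\log B)^{r-1}.
\]

Let $K$ be a function field. In the cone chosen for $\Sigma$, Theorem~\ref{theo:sieve} gives
\[
\#\{x\in U(K)\mid\bh(x)=(\log q)\beta\}=(c_\Sigma(\beta)+o(1))\,q^{-K_X.\beta},
\]
where $c_\Sigma$ is a periodic function on $N_1(X)_{\bZ}$ with mean $\tau_q(X)$. Sum over the lattice points with $-K_X.\beta=d$, one residue class modulo the periods at a time, and let $\epsilon\to0$. The result is $d^{r-1}q^d$ times a periodic function of $d$, up to $o(d^{r-1}q^d)$. The mean of this function is $\alpha(X)\tau_q(X)$. If every $c_\Sigma$ is constant, then so is this function, because $-K_X$ is primitive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:fibration}]
Here $r=2$, and the two rulings of the quadric form a marking of type I. By Lemma~\ref{lemm:models}(2) no line is defined over $K$, so $X(K)\setminus U(K)$ is finite. There are two chambers. By \eqref{eq:chamber} and Lemma~\ref{lemm:models}(4), each contributes $1/2$ to $\alpha(X)$, so $\alpha(X)=1$. Now sum Theorem~\ref{theo:main}(1) over all degrees up to $d$.
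\end{proof}

\end{document}
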